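\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Res}{Res}

\title{Derivations and $C_2$-cofiniteness of the multiplet $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

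\begin{abstract}
We construct derivations on the multiplet $W$-algebras, the analogues of the triplet algebras $\W_{p,q}$ in arbitrary rank. They generate a simple Lie algebra whose invariants form the principal $W$-algebra. As an application, we decide which of these algebras are $C_2$-cofinite. The Feigin--Tipunin algebras are simple and $C_2$-cofinite. For $p,q\geq2$ the associated variety is the discriminant hypersurface, so $C_2$-cofiniteness holds only in rank one. We also prove that every triplet superalgebra $\SW_{p,q}$ is $C_2$-cofinite and has automorphism group $PSL_2(\C)\times\Z_2$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For coprime integers $p,q$, the triplet algebra $\W_{p,q}$ is cut out of a rank one lattice vertex algebra by screening operators \cite{FGST}. It is $C_2$-cofinite \cite{AM1,AM4,TW}, and its automorphism group is $PSL_2(\C)$ \cite{ALM,MS}. Building on \cite{AM4,TW}, Nakano \cite{Nak} constructed derivations on $\W_{p,q}$ by deforming the screening operators, and showed that they generate $\mathfrak{sl}_2$. He also proved that the superalgebra $\SW(m)=\SW_{1,2m+1}$ of \cite{AM2} has automorphism group $PSL_2(\C)\times\Z_2$. He left open the automorphism group and the $C_2$-cofiniteness of the general superalgebras $\SW_{p,q}$ of \cite{AM3}.

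The definition of $\W_{p,q}$ makes sense for any simple Lie algebra $\g$ and any positive rational number $\kappa$. We denote the resulting \emph{multiplet algebra} by $\M_\kappa(\g)$. If $\g$ is simply laced with root lattice $Q$ and $\kappa=p/q$, it is a subalgebra of $V_{\sqrt{pq}Q}$, and $\M_{p/q}(\mathfrak{sl}_2)=\W_{p,q}$. In higher rank the case that has been studied is $\min(p,q)=1$, which gives the algebras of Feigin and Tipunin \cite{FT}. There one family of screening operators already consists of derivations. Sugimoto obtained the group action and its invariants \cite{S1}, and proved simplicity when $\max(p,q)$ is at least the Coxeter number minus one \cite{S2}. Li and Sugimoto \cite{LS} extended this work to the other types and to $\mathfrak{osp}(1|2n)$. The $C_2$-cofiniteness of the Feigin--Tipunin algebras is conjectured in \cite[Section 3.3]{AM5}. To our knowledge it has remained open in higher rank.

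In this paper we prove the following. The first two statements hold for all simply laced $\g$ and all $\kappa\in\mathbb Q_{>0}$. In the other types they hold under condition \eqref{eq:L}, which only restricts small numerators and denominators.
\begin{enumerate}
\item A simple Lie algebra, isomorphic to $\g$ or to its Langlands dual, acts faithfully on $\M_\kappa(\g)$ by explicit derivations. The invariants form the universal principal $W$-algebra (Theorem \ref{thm:main}).
\item The Feigin--Tipunin algebras are simple and $C_2$-cofinite (Theorem \ref{thm:FT}). In all remaining cases the associated variety of $\M_\kappa(\g)$ is the discriminant in $\h/W$ (Theorem \ref{thm:disc}). Thus for simply laced $\g$,
\[
\M_{p/q}(\g)\text{ is $C_2$-cofinite}\iff \operatorname{rank}\g=1\ \text{ or }\ \min(p,q)=1 .
\]
\item Every $\SW_{p,q}$ is $C_2$-cofinite, and $\operatorname{Aut}\SW_{p,q}=PSL_2(\C)\times\Z_2$ (Theorem \ref{thm:SW}).
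\end{enumerate}
The $\mathfrak{sl}_2$-symmetry of \cite{Nak} is the case $\g=\mathfrak{sl}_2$ of the first statement. The theorem of \cite{Nak} on $\SW(m)$ is contained in the case $p=1$ of the third.

Our derivations are integrals of $p$ screening currents over ordered points of a circle. They converge absolutely, so no deformation is needed. The interpretation of such integrals as divided powers in a quantum group goes back to \cite{Fe,BMP}; see also \cite{Le}. The idea that the quantum Frobenius map should explain the $\mathfrak{sl}_2$-symmetry is that of \cite{FGST,TW}. As in \cite{S1}, we treat higher rank one simple root at a time.

To compute associated varieties, we evaluate $G$-invariant operator products at a point of $\h$. The result is a sum of exponentials with Laurent polynomial coefficients. At a point of the associated variety, the non-constant exponentials have to cancel.

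Section \ref{sec:free} collects the known results that we use, and Section \ref{sec:der} constructs the derivations. Sections \ref{sec:C2} and \ref{sec:SW} contain the applications.

\section{Free field theory and screening operators}\label{sec:free}

\subsection{Fock modules}

Let $\h$ be the complexification of a Euclidean space. For real $\mu\in\h$, let $F_\mu$ be the Fock module of \emph{charge} $\mu$. It is a polynomial ring in the operators $a_{-n}$ ($a\in\h$, $n\geq1$) applied to a top vector $\ket\mu$. We use the conformal vector $\omega$ for which $\ket\mu$ has weight $h_\mu=\frac12(\mu,\mu)-(\mu,\varrho)$, with $\varrho\in\h$ specified below. The \emph{level} of a homogeneous vector in $F_\mu$ is its weight minus $h_\mu$. The intertwining operators $\Y(\cdot,z):F_\lambda\otimes F_\mu\to z^{(\lambda,\mu)}F_{\lambda+\mu}((z))$ are normalized by
\[
\Y(\ket\lambda,z)=e^{\lambda}z^{\lambda_0}\exp\Bigl(\sum_{n>0}\frac{\lambda_{-n}}nz^n\Bigr)\exp\Bigl(-\sum_{n>0}\frac{\lambda_n}nz^{-n}\Bigr).
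\]
We call this the \emph{bosonic case}. In the \emph{NS case}, $\h=\C$ and $F_\mu$ is tensored with the Fock space of a free fermion $b(z)$. We then write $|v|\in\Z/2$ for the number of fermions in $v$, and $\tau=(a_{-1}b_{-1/2}+2\varrho\, b_{-3/2})\ket0$ for the Neveu--Schwarz vector, with modes $G_r$. In both cases the $F_\mu$ are simple $F_0$-modules. Hence \cite[Proposition 11.9]{DL}
\begin{equation}\label{eq:dom}
\Y(v,z)u\neq0\quad\text{whenever }u\neq0\text{ and }v\neq0 .
\end{equation}

\subsection{Screening operators}

Let $S(z)$ be a current of conformal weight one of the form
\begin{align*}
S(z)&=\Y(\ket\beta,z),& g&:=(\beta,\beta)&&\text{(bosonic case)},\\
S(z)&=b(z)\Y(\ket\beta,z),& g&:=(\beta,\beta)-1&&\text{(NS case)}.
\end{align*}
If $(\beta,\mu)\in\Z$, the screening operator $Q=\Res_zS(z)$ is defined on $F_\mu$. For the integrals below we assume $g>0$. Put $\zeta=e^{\pi\ii g}$ and $\delta(z)=\prod_{a<b}(z_a-z_b)$. For $u\in F_\mu$ and $\psi$ in the graded dual of $F_{\mu+n\beta}$, we have
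\begin{equation}\label{eq:corr}
\langle\psi,S(z_1)\cdots S(z_n)u\rangle=\delta(z)^g\,(z_1\cdots z_n)^{(\beta,\mu)}f(z)
\end{equation}
with a symmetric Laurent polynomial $f$. Here $z_a=|z_a|e^{\ii\theta_a}$ with $0<\theta_a<2\pi$, and $(z_a-z_b)^g=z_a^g(1-z_b/z_a)^g$. This branch extends continuously to $|z_1|\geq\dots\geq|z_n|$. On the unit circle,
\begin{equation}\label{eq:phase}
(z_a-z_b)^g=e^{\mp\pi\ii g/2}\,|z_a-z_b|^g\,e^{\ii g(\theta_a+\theta_b)/2}\qquad(a<b),
\end{equation}
with the upper sign if $\theta_a<\theta_b$. Define
\[
S^{(n)}_ru=\int_{|z_a|=r,\ \theta_1<\dots<\theta_n}S(z_1)\cdots S(z_n)u\;dz_1\cdots dz_n .
\]
This lies in the product of the weight spaces of $F_{\mu+n\beta}$. The component that raises the weight by $d$ is proportional to $r^d$. So if $S^{(n)}_ru$ is independent of $r$, it is a vector of the same weight as $u$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
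\item Suppose that $t=(\beta,\mu)+(n-1)g/2+1$ is an integer. Then $S^{[n]}:=S_r^{(n)}$ is independent of $r$ on $F_\mu$. It commutes with the Virasoro algebra, and with the $G_r$ up to sign. For a constant $c\neq0$,
\[
\langle\psi,S^{[n]}u\rangle=c\int_{|z_a|=1}|\delta(z)|^g(z_1\cdots z_n)^tf(z)\,d\theta_1\cdots d\theta_n .
\]
\item If $u'=S_r^{(n)}u$ is independent of $r$, then $S_1^{(m)}u'=\binom{m+n}{n}_{\zeta}S_1^{(m+n)}u$, where the coefficient is the Gaussian binomial coefficient.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:phase}, the integrand is the restriction to the ordered cell of a symmetric function on the torus. This gives the formula. Invariance of $d\theta$ under simultaneous rotation kills the components with $d\neq0$. The commutator with $L_k$ or $G_r$ is the integral over the torus of a sum of derivatives $\partial_{\theta_a}(|\delta|^gf_a)$ with Laurent polynomials $f_a$. It vanishes because $g>0$.

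(2) Write $S_1^{(m)}S_r^{(n)}u$ as an integral over a product of two cells and let $r\to1$. The product splits into cells indexed by shuffles. By \eqref{eq:phase}, each inversion contributes a factor $\zeta$.
\end{proof}

Up to normalization, the $S^{[n]}$ are the screening operators of \cite{TK,Fe}.

\subsection{The structure of Fock modules in rank one}\label{sub:rank1}

Let $\h=\C$, $\beta^+>0$ and $\varrho=(\beta^++\beta^-)/2$, where $\beta^\pm$ are given as follows.
\begin{itemize}
\item Bosonic case: $p,q\geq1$ are coprime, $(\beta^+)^2=2q/p$, and $\beta^+\beta^-=-2$.
\item NS case: $q>p\geq1$, $q-p$ is even, $\gcd(p,\frac{q-p}2)=1$, $(\beta^+)^2=q/p$, and $\beta^+\beta^-=-1$.
\end{itemize}
Let $S^\pm(z)$ and $Q^\pm$ be the corresponding currents and screening operators. For $S^+$ we have $g>0$, and $\zeta$ is a primitive $p$-th root of unity. Put
\[
\gamma=p\beta^+=-q\beta^-,\qquad F[n]=F_{n\gamma/2}.
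\]
Here $n\in\Z$, and $n$ is always even in the NS case. Let $K[n]\subset F[n]$ be the intersection of $\ker Q^+$ (omitted if $p=1$) and $\ker Q^-$ (omitted if $q=1$). The sum of the $K[n]$ over even $n$ is $\W_{p,q}$ in the bosonic case and $\SW_{p,q}$ in the NS case. In $\SW_{p,q}$ the vertex operators are $Y(v,z)u=(-1)^{pk|v|}\Y(v,z)u$ for $u\in F_{k\gamma}$.

Let $\V\subset F_0$ be the universal Virasoro (resp.\ Neveu--Schwarz) vertex algebra, and let $L(\Delta)$ be its simple module of lowest weight $\Delta$. Put
\[
\Delta_m=\tfrac14\bigl((m+2)p-2\bigr)\bigl((m+2)q-2\bigr)\qquad(m\geq0)
\]
in the bosonic case, and half of this number in the NS case. Write $X_0=\V$ and $X_m=L(\Delta_m)$ for $m\geq1$.

\begin{prop}[\cite{FF,Fe,IK}]\label{prop:fock}
\begin{enumerate}
\item The composition factors of $F[n]$ have multiplicity one. Its socle is $\bigoplus L(\Delta_m)$, summed over $m\geq|n|$ with $m\equiv n\bmod2$.
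\item $K[n]=\bigoplus X_m$, summed over the same $m$. If $\min(p,q)=1$, then $\V=L(\Delta_0)$. Otherwise $L(\Delta_0)$ is the maximal ideal of $\V$.
\item In the bosonic case with $p,q\geq2$,
\[
\Soc F[n]=K[n]\cap\operatorname{im}S^{+[p-1]}=K[n]\cap\operatorname{im}S^{-[q-1]}.
\]
\end{enumerate}
\end{prop}

This combines the structure theorem for Fock modules with the exactness of the Felder complexes away from their cohomology $L(0)$. For $p,q\geq2$ the socle series has three layers, and the middle layer consists of two series of simple modules. The kernel of $Q^+$ consists of the socle and one of these series, and the kernel of $Q^-$ of the socle and the other. They share only the socle and the vacuum factor. The bosonic statements are reviewed in \cite{TW} and \cite[Section 2]{Nak}. For the NS case with $p=1$, see also \cite{AM2}.

\subsection{The multiplet algebras}\label{sub:mult}

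Let $\g$ be a simple Lie algebra of rank $\ell$, with Cartan subalgebra $\h\cong\h^*$, simple roots $\alpha_i$, and Weyl group $W$ with simple reflections $\sigma_i$. Long roots have square length $2$. For $\kappa>0$ put
\[
\beta_i^+=\alpha_i/\sqrt\kappa,\qquad\beta_i^-=-\sqrt\kappa\,\alpha_i^\vee,\qquad\varrho=\rho/\sqrt\kappa-\sqrt\kappa\,\rho^\vee .
\]
These define bosonic currents $S_i^\pm(z)$. For $i\neq j$ we have $(\beta_i^+,\beta_j^-)\in\Z_{\geq0}$. Hence
\begin{equation}\label{eq:comm}
S_i^+(z)S_j^-(y)=(-1)^{(\beta_i^+,\beta_j^-)}S_j^-(y)S_i^+(z)\qquad(i\neq j),
\end{equation}
and the two currents interact only through a polynomial factor in $z-y$.

For each $i$, the splitting $\h=\C\alpha_i\oplus\alpha_i^\perp$ writes $F_\mu$ as the tensor product of a rank one Fock module and a Fock module $F^\perp_\mu$. Let $\V_i$ be the Virasoro algebra of the first factor. Let $\W^\kappa\subset F_0$ be the universal principal $W$-algebra of $\g$ at level $\kappa-h^\vee$, embedded by the Miura map. We use three facts about it.

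\begin{enumerate}
\item[(W1)] $\W^\kappa\subset\V_i\otimes F_0^\perp$ for every $i$. It is freely generated by vectors $P_1,\dots,P_\ell$ of weights $d_1,\dots,d_\ell$. Their terms of top polynomial degree are basic $W$-invariants $\bar P_1,\dots,\bar P_\ell$ in the variables $a_{-1}$ \cite{FFr,Ar2}.
\item[(W2)] Put $\Lambda=\sqrt\kappa(\varrho-\mu)$. Suppose that $2((\Lambda,\alpha)+n\kappa)/(\alpha,\alpha)\notin\Z_{>0}$ for all roots $\alpha$ and all $n\geq1$. Then $F_\mu$ is a simple $\W^\kappa$-module. Indeed, $F_\mu$ has the character of the Verma module with the same highest weight. That Verma module is the reduction of an affine Verma module with antidominant finite part. The latter is simple by \cite{KK}, and so is its reduction by \cite{Ar1}.
\item[(W3)] For a dominant integral weight $\bar\lambda$, let $T^\kappa_{\bar\lambda}$ be the Drinfeld--Sokolov reduction of the Weyl module. Its dimension at each level is independent of $\kappa$. Its top is a line with the same highest weight as $\ket{-\bar\lambda/\sqrt\kappa}$. For irrational $\kappa$ it is simple and is the submodule of the Fock module generated by this vector \cite{AF}. For every $\kappa$ it is $C_1$-cofinite \cite[Proposition 4.1]{CDN}.
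\end{enumerate}

Now let $\kappa$ be rational. Define coprime positive integers $p_i^\pm$ by $(\beta_i^\pm,\beta_i^\pm)=2p_i^\mp/p_i^\pm$, and put $a^\pm_{ij}=2(\beta_i^\pm,\beta_j^\pm)/(\beta_i^\pm,\beta_i^\pm)$. We assume, for both signs, that
\begin{equation}\label{eq:L}
i\neq j,\ \ p_j^\pm\geq2\quad\Longrightarrow\quad p_i^\pm>-a_{ij}^\pm .
\end{equation}
This is Lusztig's condition for the quantum Frobenius map \cite[35.1.2]{Lu}. It always holds in the simply laced case, where $\kappa=p/q$ gives $p_i^+=p$ and $p_i^-=q$. Since the Dynkin diagram is connected, \eqref{eq:L} implies that for each sign the $p_i^\pm$ are either all equal to $1$ or all at least $2$.

Put $\gamma_i=p_i^+\beta_i^+=-p_i^-\beta_i^-$ and $n_i(\mu)=2(\gamma_i,\mu)/(\gamma_i,\gamma_i)$. Then
\[
n_i(\gamma_j)=p_j^+a^+_{ij}/p_i^+=p_j^-a_{ij}^-/p_i^- .
\]
This is an integer, because $p_i^+$ and $p_i^-$ are coprime. So the $\gamma_i$ are the simple roots of a simple Lie algebra $\g^\sharp$ with Weyl group $W$, isomorphic to $\g$ or to its Langlands dual. Let $G$ be the adjoint group of $\g^\sharp$.

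The lattice $L=\bigoplus\Z\gamma_i$ is even. Its vertex algebra is $V_L=\bigoplus_{\mu\in L}F_\mu$, with $Y=\varepsilon(\lambda,\mu)\Y$ on $F_\lambda\otimes F_\mu$. Here $\varepsilon$ is a bimultiplicative sign with $\varepsilon(\lambda,\mu)\varepsilon(\mu,\lambda)=(-1)^{(\lambda,\mu)}$. Using Subsection \ref{sub:rank1} in the direction $\gamma_i$, with $(p,q)=(p_i^+,p_i^-)$, we define the vertex subalgebras
\[
K^{(i)}=\bigoplus_{\mu\in L}K[n_i(\mu)]\otimes F_\mu^\perp,\qquad \M=\M_\kappa(\g)=\bigcap_iK^{(i)} .
\]
Thus $\M$ is the common kernel of those $Q_i^\pm$ for which $p_i^\pm\geq2$. We call $\M$ a \emph{Feigin--Tipunin algebra} if all $p_i^+$, or all $p_i^-$, equal $1$.

\section{Derivations on the multiplet algebras}\label{sec:der}

\subsection{The divided power}

Let $S(z)$ be a current with $g>0$ such that $\zeta$ is a primitive $p$-th root of unity, and put $\gamma=p\beta$. Call $u\in F_\mu$ \emph{admissible} if $(\beta,\mu)\in\Z$, and either $p=1$ or $Qu=0$. By the commutator formula for $Q$, products of admissible vectors are admissible.

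A \emph{loop} is a piecewise smooth, positively oriented Jordan curve $C:[0,1]\to\C$ with base point $C(0)$. Let $C^{(n)}$ be the chain $z_a=C(t_a)$, $t_1<\dots<t_n$. On it we define $\delta(z)^g$ by using in every factor the same continuous branch of $\log(C(t)-C(t'))$, $0<t<t'<1$. For $n=p$ the result does not depend on this branch, since $\zeta^{p(p-1)}=1$.

By Stokes' theorem, integrals of $\delta^gf\,dz$ over $C^{(n)}$ are invariant under isotopies that fix the base point and avoid the singularities of $f$. The faces where two points collide do not contribute: if they are cut off at distance $\epsilon$, their contribution is $O(\epsilon^g)$.

\begin{lem}\label{lem:van}
Let $0<n<p$, and let $c$ be a point inside a loop $C$. Let $f(z_1,\dots,z_n)$ be symmetric, continuous up to $C$, and holomorphic inside $C$ except for poles along $z_a=c$. If $\Res_{z_n=c}\delta^gf=0$ identically, then $\int_{C^{(n)}}\delta^gf\,dz=0$.
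\end{lem}

\begin{proof}
Fix $(z_1,\dots,z_{n-1})\in C^{(n-1)}$. The function $\prod_{a<n}(z_a-z_n)^g$ has a holomorphic branch for $z_n$ inside $C$. With this branch, the integral over $z_n\in C$ vanishes by the residue theorem. Each time $z_n$ passes one of the $z_a$, the ratio of this branch to the one prescribed on $C^{(n)}$ changes by the same factor $\xi\in\{\zeta,\zeta^{-1}\}$. Integrating over the other variables, we obtain
\[
(1+\xi+\dots+\xi^{n-1})\int_{C^{(n)}}\delta^gf\,dz=0 .
\]
The first factor is non-zero because $n<p$.
\end{proof}

\begin{prop}\label{prop:D}
Let $u\in F_\mu$ be admissible.
\begin{enumerate}
\item $Du:=S_r^{(p)}u$ is independent of $r$.
\item If $v\in F_\lambda$ is admissible, then
\[
D\,\Y(v,w)u=\Y(Dv,w)u+\eta\,\Y(v,w)Du .
\]
Here $\eta=(-1)^{(\gamma,\lambda)}$ in the bosonic case, and $\eta=(-1)^{(\gamma,\lambda)+p|v|}$ in the NS case.
\item In the bosonic case, let $(\beta,\lambda)=-mg/2$ for an integer $0\leq m<p$. Then, for a constant $\eta'\neq0$,
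\[
S_1^{(p)}\Y(\ket\lambda,w)u=\eta'\,\Y(\ket\lambda,w)Du .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $p=1$ all three statements follow from Cauchy's theorem. Let $p\geq2$.

Suppose that $f$ satisfies the hypotheses of Lemma \ref{lem:van} with $n=p$. Then $\int_{C^{(p)}}\delta^gf\,dz$ is also invariant under isotopies that move the base point. Indeed, the additional boundary terms are integrals over $C^{(p-1)}$ with the remaining variable at the base point, and these vanish by the lemma. This proves (1).

For (2) and (3), consider
\[
\Phi=\langle\psi,S(z_1)\cdots S(z_p)\Y(v,w)u\rangle=w^{(\lambda,\mu)}\delta(z)^g\prod_a(z_a-w)^{(\beta,\lambda)}f(z,w),
\]
with $v=\ket\lambda$ in case (3). The function $f$ is rational and symmetric in the $z_a$, which have poles only at $0$ and $w$. The residue of $\Phi$ at $z_p=0$ vanishes because $Qu=0$. In case (2), the residue at $z_p=w$ vanishes because $Qv=0$.

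It suffices to treat $w$ in a small open set. Take it inside the unit disc, near $1$, and below the real axis. Let $C$ be the unit circle based at $1$. Draw a chord from $1$ that separates $0$ from $w$. It gives loops $C_0$ and $C_w$, based at $1$, around these two points.

Push a thin slit along the chord towards $1$. This deforms $C$ into $C_0$ followed by $C_w$. In the limit, the integral over $C^{(p)}$ splits according to the number $n$ of points on $C_0$. If $0<n<p$, fix the points on $C_w$. The factors that involve them are holomorphic inside $C_0$, so the term vanishes by Lemma \ref{lem:van}. Hence
\begin{equation}\label{eq:split}
\int_{C^{(p)}}\Phi=\int_{C_0^{(p)}}\Phi+\int_{C_w^{(p)}}\Phi .
\end{equation}
The left side is $\langle\psi,S_1^{(p)}\Y(v,w)u\rangle$.

Shrink $C_0$ to a small circle about $0$. The first term becomes $\langle\psi,\Y(v,w)Du\rangle$ times the phase produced by moving $\Y(v,w)$ past $p$ currents. In case (2) this phase is $\eta$. In case (2) we may also shrink $C_w$ to a small circle about $w$. By associativity the second term is then $\langle\psi,\Y(Dv,w)u\rangle$. This proves (2).

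It remains to show that the second term vanishes in case (3). Keeping the base point fixed, deform $C_w$ to the circle with centre $w$ through $1$. Now $f$ has no pole at $w$. After an affine change of variable, the term is a multiple of
\[
J(g)=\int_{|z_a|=1,\ \theta_1<\dots<\theta_p}\delta(z)^g(z_1\cdots z_p)^{-mg/2}\phi(z)\,dz ,
\]
where $\phi$ is symmetric and holomorphic on the closed polydisc. Keep $p$, $m$ and $\phi$ fixed, and let $g>0$ vary.

As in Lemma \ref{lem:basic}(2), $\binom p{m+1}_\zeta J(g)$ is the integral of the same integrand over the region where the first $p-m-1$ variables and the last $m+1$ variables are ordered separately. Call the last variables $y_0,\dots,y_m$. By \eqref{eq:phase}, the integral over them is a multiple of
\[
\int_{|y_b|=1}|\delta(y)|^g\,y_0\cdots y_m\,\phi(z,y)\prod_{a,b}(1-y_b/z_a)^g\,d\theta .
\]
The function multiplying $|\delta(y)|^g$ is a uniform limit of polynomials in $y$ without constant term. So this integral is zero by rotation invariance. For irrational $g$ the Gaussian binomial coefficient is non-zero, hence $J(g)=0$. By continuity $J$ vanishes identically.
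\end{proof}

\subsection{The $\mathfrak{sl}_2$-symmetry in rank one}

We return to Subsection \ref{sub:rank1}. Let $K=\bigoplus_nK[n]$, and let $H$ act on $K[n]$ by $n$. Let $D^+$ be the divided power of $S^+$. In the bosonic case, let $D^-$ be that of $S^-$, formed with $q$ currents.

\begin{thm}\label{thm:rank1}
\begin{enumerate}
\item $D^+$ maps $K[n]$ to $K[n+2]$. It commutes with the Virasoro algebra, and with the $G_r$ up to sign. Moreover $(D^+)^m$ maps $X_m\subset K[-m]$ isomorphically onto $X_m\subset K[m]$.
\item In the bosonic case, $[D^+,D^-]=cH$ on $K$ for a constant $c\neq0$.
\item In the NS case, $\E=(-1)^{pn/2}D^+$ on $K[n]$ extends to an $\mathfrak{sl}_2$-triple $(\E,H,\F)$ of derivations of $\SW_{p,q}$, with invariants $\V$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Write $D=D^+$ and $\beta=\beta^+$. We have $D\omega=0$, and $D\tau=0$ in the NS case. This is clear for $p=1$, and for $p\geq2$ it holds because $h_\gamma\geq3$. By Proposition \ref{prop:D}(2), $D$ is therefore a homomorphism that kills $\V$. It maps simple submodules into the socle, so it preserves $K$.

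Fix $m\geq1$ and put $\nu=-m\gamma/2-(p-1)\beta$, so that $h_\nu=\Delta_m$. For $0\leq j\leq m$ put
\[
n_j=(j+1)p-1,\qquad u_j=S^{+[n_j]}\ket\nu\in F[2j-m].
\]
Lemma \ref{lem:basic}(1) applies, with
\[
t=1-(m+1-j)q\quad\text{(bosonic)},\qquad t=1-\tfrac12\bigl((m+1-j)q+n_j-1\bigr)\quad\text{(NS)}.
\]
We claim that $u_j\neq0$. Write $n=n_j$.

In the bosonic case, the function $f$ in \eqref{eq:corr} runs through all symmetric polynomials as $\psi$ varies. Since $t\leq0$, we may take $f=(z_1\cdots z_n)^{-t}$. The integral is then positive.

In the NS case, write $\sqrt2\,b(z)$ as the sum of the two charged fermions of the lattice superalgebra $V_\Z$, as in the standard treatment of Pfaffian wave functions \cite{CGT}. Project to the charge $\lceil n/2\rceil-\lfloor n/2\rfloor$. The surviving terms are indexed by decompositions $\{1,\dots,n\}=A\sqcup B$ with $|A|=\lceil n/2\rceil$. The original boson supplies the sums of the power sums of $z_A$ and $z_B$, and the boson of $V_\Z$ supplies their differences. So for any polynomial $\phi$ that is symmetric in each of its two sets of variables, some $\psi$ gives
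\[
f=\sum_{A,B}\delta(z_A)^2\delta(z_B)^2\phi(z_A,z_B).
\]
Since $-t\geq\lceil n/2\rceil-1$, we may take $\phi=\prod_Az_a^{1-|A|-t}\prod_Bz_b^{1-|B|-t}$. On the torus this gives
\[
(z_1\cdots z_n)^tf=\pm\sum_{A,B}|\delta(z_A)|^2|\delta(z_B)|^2 .
\]
So the integral is again non-zero, and the claim follows.

Thus $u_j$ is a singular vector of weight $\Delta_m$. By Proposition \ref{prop:fock}(1) it is the top vector of $X_m$. Lemma \ref{lem:basic}(2) and the $q$-Lucas theorem give, for $j<m$,
\[
Du_j=\binom{n_j+p}p_\zeta u_{j+1}=(j+1)u_{j+1}.
\]
This proves (1).

By (1), there is a unique operator $D'$ for which $(D,H,D')$ is an $\mathfrak{sl}_2$-triple on $K$. The multiplicity space of $X_m$ is then irreducible of dimension $m+1$. A linear map between locally finite $\mathfrak{sl}_2$-modules that commutes with the raising operator and with $H$ also commutes with the lowering operator. We apply this to the coefficients of the vertex operators.

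(3) The signs in Proposition \ref{prop:D}(2) and in the definition of $Y$ show that $\E$ is a derivation. By the preceding remark, so is the corresponding lowering operator $\F$.

(2) For $v\in K[n]$, the sign $\eta=(-1)^{pqn}$ depends only on the parity of $n$. By the same remark, $D'$ satisfies the Leibniz rule of Proposition \ref{prop:D}(2). So does $D^-$.

By (1) with $p$ and $q$ exchanged, $D^-$ is non-zero on $X_1\subset K[1]$. Choose $c\neq0$ such that $D^--cD'$ vanishes there. It also vanishes on $X_1\subset K[-1]$ and on $\V$. Hence it vanishes on the span $K'$ of $\V$ and all iterated products of the two copies of $X_1$.

The space $K'$ is stable under $\V$ and $\mathfrak{sl}_2$. By \eqref{eq:dom} it contains a non-zero product of $m$ vectors from $X_1\subset K[1]$. This product lies in $\ker D\cap K[m]=X_m$. Therefore $K'=K$ and $D^-=cD'$.
\end{proof}

\subsection{The symmetry in arbitrary rank}

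Let $D_i^\pm$ and $c_i$ be the operators and the constant of Theorem \ref{thm:rank1} in the direction $\gamma_i$. On $K^{(i)}\cap F_\mu$ define
\[
\E_i=\varepsilon(\gamma_i,\mu)D_i^+,\qquad\F_i=c_i^{-1}\varepsilon(\gamma_i,\mu-\gamma_i)D_i^-,\qquad H_i=n_i(\mu).
\]
By Proposition \ref{prop:D}(2) and Theorem \ref{thm:rank1}, these form an $\mathfrak{sl}_2$-triple of derivations of $K^{(i)}$ that kill $\omega$.

\begin{thm}\label{thm:main}
The operators $\E_i,\F_i,H_i$ preserve $\M$ and satisfy the Chevalley--Serre relations of $\g^\sharp$. They integrate to a faithful action of $G$ on $\M$ by automorphisms, and $\M^G=\W^\kappa$.
\end{thm}

For the faithfulness we need vectors of non-zero charge. Call $\lambda\in L$ \emph{dominant} if $n_i(\lambda)\geq0$ for all $i$.

\begin{lem}\label{lem:exist}
For every dominant $\lambda\in L$ there is a non-zero vector $u_\lambda\in\M\cap F_\lambda$. If all $p_i^+=1$, it can be chosen so that $\Y(\ket{-\lambda},w)u_\lambda$ has a non-zero vacuum component.
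\end{lem}

\begin{proof}
At first let $\kappa>0$ be any real number. For an integral weight $\br$ and an integral coweight $\bs$ of $\g$, put $r_i=(\br,\alpha_i^\vee)$ and $s_i=(\bs,\alpha_i)$. Let $F_{\br,\bs}$ be the Fock module of charge $\varrho-\br/\sqrt\kappa+\sqrt\kappa\,\bs$. Lemma \ref{lem:basic}(1) and (W1) give $\W^\kappa$-homomorphisms
\begin{align*}
S_i^{+[r_i]}&:F_{\br,\bs}\to F_{\sigma_i\br,\bs}&&(r_i\geq0,\ t=s_i),\\
S_i^{-[s_i]}&:F_{\br,\bs}\to F_{\br,\sigma_i\bs}&&(s_i\geq0,\ t=r_i).
\end{align*}
Now fix dominant $\br$ and $\bs$. Composing along a reduced word for the longest element $w_0$ gives maps
\[
F_{-w_0\br,-\bs}\to F_{-\br,-\bs},\qquad F_{-\br,-w_0\bs}\to F_{-\br,-\bs}.
\]
Let $u^+$ and $u^-$ be the images of the top vectors. By choosing the word, we can make the last factor $S_i^{+[r_i]}$, respectively $S_i^{-[s_i]}$, for any given $i$.

We first show that $u^-\neq0$. The proof for $u^+$ is the same. Compute the successive factors on circles of increasing radii, and let $i(a)$ be the index of the current at $z_a$. The $\beta_i^-$ are linearly independent. So there is a functional $\psi$ whose value on the normally ordered product of all the currents, applied to the top vector, is $\prod_az_a^{r_{i(a)}}$ apart from the zero mode factors. This monomial cancels the factors $z_a^t$ of Lemma \ref{lem:basic}(1).

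What remains of the integrand is one factor $|\delta|^g$ for each circle, times a product of powers of $1-z'/z$, where $z'$ lies on a smaller circle than $z$. Expand this product. Every non-constant monomial has positive degree in the variables of the innermost circle that it involves. It therefore integrates to zero, by rotation of that circle. The constant term gives a product of positive integrals. Hence $\langle\psi,u^-\rangle\neq0$.

For irrational $\kappa$, both source modules are simple by (W2), since $\br$ and $\bs$ are dominant. Their images are simple submodules of $F_{-\br,-\bs}$. The dimension of such an image at level $N$ is asymptotic to that of $F_{-\br,-\bs}$ as $N\to\infty$. So any two of the images intersect, and hence coincide. Therefore the vectors $u^\pm$, for all reduced words, are proportional. They are non-zero and depend continuously on $\kappa$, so they are proportional for every $\kappa>0$.

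Return to our rational $\kappa$, and take $r_i=(n_i(\lambda)+1)p_i^+-1$ and $s_i=p_i^--1$. Then $F_{-\br,-\bs}=F_\lambda$. The vector $u_\lambda=u^-$ lies in the images of $S_i^{+[r_i]}$ and $S_i^{-[s_i]}$ for all $i$. Since $p_i^+\mid r_i+1$ and $p_i^-\mid s_i+1$, Lemma \ref{lem:basic}(2) shows that $Q_i^\pm u_\lambda=0$ whenever $p_i^\pm\geq2$. So $u_\lambda\in\M$.

Finally, let all $p_i^+=1$, so that $(-\lambda,\beta_i^-)=r_i$. Taking the vacuum component of $\Y(\ket{-\lambda},1)(\cdot)$ is a functional on $F_\lambda$. Its value on the normally ordered product above is $\prod_a(1-z_a)^{r_{i(a)}}$. Only the homogeneous part of degree $\sum_ar_{i(a)}$ contributes to the integral. This part is $\pm\prod_az_a^{r_{i(a)}}$. So the vacuum component equals $\pm\langle\psi,u^-\rangle\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u\in\M\cap F_\mu$ and $j\neq i$. If $p_j^-\geq2$, then $Q_j^-D_i^+u=0$ by \eqref{eq:comm}. If $p_j^+\geq2$, apply Proposition \ref{prop:D}(3) with $\beta=\beta_i^+$, $\lambda=\beta_j^+$ and $m=-a_{ij}^+$. This is allowed by \eqref{eq:L}. Taking the residue in $w$ gives $Q_j^+D_i^+u=0$. So $\E_i$ preserves $\M$, and by symmetry so does $\F_i$.

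By \eqref{eq:comm}, $D_i^+D_j^-=(-1)^{(\gamma_i,\gamma_j)}D_j^-D_i^+$ on $\M$ for $i\neq j$. This means that $[\E_i,\F_j]=0$. The relations involving $H_i$ are clear. The weight spaces of $\M$ are finite-dimensional, so the Serre relations follow from the representation theory of $\mathfrak{sl}_2$. The charges lie in the root lattice $L$, so the action integrates to $G$. It is non-trivial by Lemma \ref{lem:exist}, and hence faithful.

By Theorem \ref{thm:rank1}, $\M^G=\bigcap_i\V_i\otimes F_0^\perp$. This contains $\W^\kappa$. For the reverse inclusion we use a codimension two argument (compare \cite[Appendix B]{BFN}). Filter $F_0$ by polynomial degree. The associated graded rings of $F_0$, $\V_i\otimes F_0^\perp$ and $\W^\kappa$ are the coordinate rings of the jet schemes of $\h$, $\h/\sigma_i$ and $\h/W$.

Let $f$ be the leading term of an element of $\M^G$. It is $W$-invariant. So for large $N$ and every reflection $\sigma$, it is a function on the space $J_N(\h/\sigma)$ of $N$-jets. It descends to a function on $J_N(\h/W)$ over the regular locus. The map $\h/\sigma\to\h/W$ is \'etale at points whose stabilizer is $\langle\sigma\rangle$. Hence the descended function is regular over these points too. The remaining locus has codimension at least two in the affine space $J_N(\h/W)$. Thus $f$ is the leading term of an element of $\W^\kappa$, and induction on the degree gives $\M^G=\W^\kappa$.
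\end{proof}

Suppose that a charge $\mu$ occurs in $\M$ in weight $\Delta$. Then so do all its $W$-conjugates, and therefore $\Delta\geq\max_{\sigma\in W}h_{\sigma\mu}\geq\frac12(\mu,\mu)$. In particular $\M$ is $\Z_{\geq0}$-graded, and its weight zero space is $\C\ket0$.

\section{Application to $C_2$-cofiniteness}\label{sec:C2}

\subsection{The associated variety}

In this subsection $\A$ is either $\M$ or $\SW_{p,q}$. In the second case $G=PSL_2(\C)$, $W=\{\pm1\}$ and $\A^G=\V$. Put $R(\A)=\A/C_2(\A)$. The associated variety $X_\A$ is the set of algebra homomorphisms $R(\A)\to\C$.

For $x\in\h$, let $\chi_x:F_0\to\C$ be the evaluation that sends $a_{-1}$ to $(a,x)$ and all other creation operators to zero. It defines a character of $R(F_0)$. By (W1), the characters of $R(\A^G)$ are the restrictions of the $\chi_x$, and they are parametrized by $[x]\in\h/W$. The formula for $\Y$ shows that
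\begin{equation}\label{eq:exp}
\chi_x(Y(v,z)u)\in e^{(\mu,x)z}\,\C[z,z^{-1}]\qquad(v\in F_\mu,\ u\in F_{-\mu}).
\end{equation}

Let $v$ be homogeneous of charge $\mu\neq0$. The weight of $v_{(-1)}^n\ket0$ is linear in $n$, while $h_{n\mu}$ is quadratic in $n$. So $v$ is nilpotent in $R(\A)$. The nilradical is $G$-stable, and therefore contains every non-trivial irreducible $G$-submodule. Hence $R(\A^G)$ maps onto the reduced quotient of $R(\A)$, and
\[
X_\A\subset\h/W .
\]

\begin{lem}\label{lem:cancel}
Let $[x]\in X_\A$. Let $U$ and $U'$ be mutually dual irreducible $G$-submodules of weight spaces of $\A$. Choose dual bases $v_j$ and $v^j$, of charges $\mu_j$ and $-\mu_j$. Then for every $c\neq0$,
\[
\sum_{j:\ (\mu_j,x)=c}\chi_x\bigl(Y(v_j,z)v^j\bigr)=0 .
\]
\end{lem}

\begin{proof}
The coefficients of $\Omega(z)=\sum_jY(v_j,z)v^j$ lie in $\A^G$. Those of positive powers of $z$ also lie in $C_2(\A)$, so $\chi_x$ kills them. Thus $\chi_x(\Omega(z))$ is a Laurent polynomial. Now use \eqref{eq:exp} and the linear independence of the functions $e^{cz}$ over $\C[z,z^{-1}]$.
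\end{proof}

\begin{lem}\label{lem:nonzero}
Let $x$ be regular. Then $\chi_x$ is non-zero on every non-zero $\A^G$-submodule of $F_0$.
\end{lem}

\begin{proof}
Choose a basis $y^1,\dots,y^\ell$ of $\h$ with $(y^j,x)=\delta_{j1}$. View elements of $F_0$ as polynomials in $T=y^1_{-1}$, with coefficients in the other creation operators.

First let $\A=\M$, and let $k\geq1$. Consider the mode of $P_s$ that lowers the weight by $k-d_s+1$. It raises the degree in $T$ by at most $d_s-1$. To see this, note that $P_s-\bar P_s$ consists of monomials of degree less than $d_s$, each with a differentiated factor, and that differentiated fields do not contain $T$. The part that raises the degree by exactly $d_s-1$ is
\[
T^{d_s-1}\bigl(d\bar P_s(x)\bigr)_k,
\]
with the term $\partial/\partial T$ omitted when $k=1$. Since $x$ is regular, the differentials $d\bar P_s(x)$ span $\h$.

In the NS case, the corresponding parts of $L_{k-1}$ for $k\geq2$, and of $G_{r-1}$ for $r\geq\frac12$, are non-zero multiples of $Ta_k$ and $Tb_r$.

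Take a non-zero homogeneous vector in the submodule. If its leading coefficient in $T$ is not constant, one of these modes replaces that coefficient by a non-zero polynomial of smaller degree. Repeating this, we reach a homogeneous vector with leading term $T^d$. The value of $\chi_x$ on it is $1$.
\end{proof}

\begin{prop}\label{prop:reg}
If $x$ is regular, then $[x]\notin X_\A$.
\end{prop}

\begin{proof}
Each weight space of $\A$ is a self-dual $G$-module, because the diagram automorphism $-w_0$ preserves the data defining $\A$. So some non-trivial irreducible module $U$ and its dual both occur in $\A$. Let $N$ and $N'$ be their multiplicity spaces.

Choose $\theta$ such that $\operatorname{Re}(e^{\ii\theta}x)$ is regular, and let $\mu$ be the weight of $U$ that maximizes the pairing with this vector. Then $\mu$ has multiplicity one, $(\mu,x)\neq0$, and no other weight of $U$ takes the same value on $x$.

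Suppose that $[x]\in X_\A$. By Lemma \ref{lem:cancel}, $\chi_x$ kills all products of a vector in $U_\mu\otimes N$ with a vector in $U^*_{-\mu}\otimes N'$. These products span an $\A^G$-submodule of $F_0$, which is non-zero by \eqref{eq:dom}. This contradicts Lemma \ref{lem:nonzero}.
\end{proof}

\subsection{The case $p_i^\pm\geq2$}

\begin{thm}\label{thm:disc}
Suppose that all $p_i^\pm\geq2$. Then $X_\M$ is the discriminant, that is, the image in $\h/W$ of the root hyperplanes. If $\ell\geq2$, then $\M$ has infinitely many simple modules and is not $C_2$-cofinite.
\end{thm}

\begin{proof}
By Proposition \ref{prop:reg}, it suffices for the first statement to show that $[x]\in X_\M$ whenever $(x,\gamma_i)=0$ for some $i$. Put
\[
I=\bigoplus_{\mu\in L}\Soc F[n_i(\mu)]\otimes F_\mu^\perp,\qquad J=I\cap\M .
\]
By \eqref{eq:dom} and Proposition \ref{prop:fock}(2), $I$ is spanned by the vectors $a_{(n)}u$ with $a\in L(\Delta_0)\subset\V_i$ and $u\in K^{(i)}$. So $I$ is the ideal of $K^{(i)}$ generated by $L(\Delta_0)$, and $J$ is an ideal of $\M$.

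We claim that $J$ is $G$-stable. It is stable under $\E_i$ and $\F_i$ by Theorem \ref{thm:rank1}. Let $j\neq i$. On $\M$, the operator $\E_j$ agrees up to sign with the weight-preserving component of an ordered integral of the currents $S_j^+$. That component is defined on every Fock module. By \eqref{eq:comm} it commutes up to sign with $S_i^{-[p_i^--1]}$. By Proposition \ref{prop:fock}(3), $J$ is the intersection of $\M$ with the image of the latter operator. So $\E_jJ\subset J$. The same argument with the opposite signs gives $\F_jJ\subset J$.

The ideal $J$ contains every vector of $\M$ whose charge $\mu$ satisfies $n_i(\mu)\neq0$. Every non-trivial irreducible $G$-module has such a weight. Hence
\[
\M/J=\W^\kappa/(\W^\kappa\cap J)\ \subset\ L(0)\otimes F_0^\perp .
\]
If $(x,\gamma_i)=0$, then $\chi_x$ kills $I\cap F_0$, because $\Delta_0>0$. So $\chi_x$ defines a character of $R(\M/J)$, and $[x]\in X_\M$.

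Finally, $\M$ acts on $L(0)\otimes F_\nu^\perp$ for every real $\nu\perp\gamma_i$. The top vector generates a module with a simple quotient of lowest weight $h_\nu$. For $\ell\geq2$ these weights take infinitely many values.
\end{proof}

For $\ell=1$ the discriminant is a point, and $\M=\W_{p,q}$ is $C_2$-cofinite \cite{TW}.

\subsection{The Feigin--Tipunin algebras}

\begin{thm}\label{thm:FT}
Every Feigin--Tipunin algebra $\M$ is simple and $C_2$-cofinite.
\end{thm}

\begin{proof}
Passing to the Langlands dual exchanges the two families of currents. So we may assume that all $p_i^+=1$. For dominant $\lambda\in L$, the vector $\ket{-\lambda}$ is then the top of $X_{n_i(\lambda)}$ in each direction $i$. It lies in $\M$ and is a lowest weight vector for $G$. We divide the proof into five steps.

\medskip\noindent\emph{Step 1: $X_\M$ is a point.}
Fix a dominant $\lambda\neq0$, and let $U$ be the irreducible $G$-module generated by $\ket{-\lambda}$. The vacuum component of $Y(v,z)u$ is a $G$-invariant pairing. By Lemma \ref{lem:exist}, it pairs $U$ non-degenerately with an irreducible submodule $U'$ of some weight space. For dual bases we get
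\[
\chi_x\bigl(Y(v_j,z)v^j\bigr)=z^{-N}(1+O(z)),
\]
with $N$ independent of $j$. A non-empty sum of such series is non-zero. So if $[x]\in X_\M$, Lemma \ref{lem:cancel} forces $(\mu_j,x)=0$ for all $j$. The weights of $U$ span $\h$, and hence $x=0$.

\medskip\noindent\emph{Step 2: $\M$ is simple.}
The maximal proper ideal $I$ is unique, hence $G$-stable. Suppose that it contains a homogeneous vector $a\neq0$ of charge $\nu$ and level $d$.

Let $a_\mu$ be the level $d$ component of $\Y(a,1)\ket\mu$. It depends polynomially on $\mu$, and $a_0=a$. By (W2), $F_{\mu+\nu}$ is a simple $\W^\kappa$-module for very general $\mu$. So some product of modes of $\W^\kappa$ sends $a_\mu$ to $c(\mu)\ket{\mu+\nu}$, where $c$ is a non-zero polynomial.

The $\mu\in L$ for which $-\mu$ and $-\mu-\nu$ are both dominant form a Zariski dense set. Choosing one with $c(\mu)\neq0$, we get $\ket{\mu+\nu}\in I$. Lemma \ref{lem:exist} then gives $\ket0\in I$, a contradiction.

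\medskip\noindent\emph{Step 3: the multiplicity spaces are $C_1$-cofinite.}
For dominant $\lambda$ put $m_i=n_i(\lambda)$ and
\[
N_\lambda=\{u\in\M\cap F_{-\lambda}:\F_iu=0\text{ for all }i\}=\bigcap_iX_{m_i}\otimes F_{-\lambda}^\perp .
\]
The multiplicity spaces of a compact group acting on a simple vertex operator algebra are simple modules for the invariants \cite{DLM}. So $N_\lambda$ is a simple $\W^\kappa$-module, with top vector $\ket{-\lambda}$. The weight $\bar\lambda=\sqrt\kappa\,\lambda$ is dominant integral for $\g$. By (W3), $N_\lambda$ is a subquotient of $T_{\bar\lambda}^\kappa$.

For $\kappa'>0$, let $Z_i(\kappa')$ be the $\V_i\otimes F_0^\perp$-submodule generated by $\ket{-\bar\lambda/\sqrt{\kappa'}}$. Both for irrational $\kappa'$ and for $\kappa'=\kappa$, its Virasoro factor is simple, with generating function of levels $(1-\mathsf q^{m_i+1})/\prod_{n\geq1}(1-\mathsf q^n)$ \cite{FF}. At each level, $Z_i(\kappa')$ is spanned by vectors that depend continuously on $\kappa'$. Hence $Z_i(\kappa')$ converges to $Z_i(\kappa)$, level by level, as irrational $\kappa'$ tend to $\kappa$.

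For irrational $\kappa'$, the intersection $\bigcap_iZ_i(\kappa')$ contains $T_{\bar\lambda}^{\kappa'}$. By semicontinuity, $N_\lambda=\bigcap_iZ_i(\kappa)$ is at least as large as $T_{\bar\lambda}^\kappa$ at each level. Therefore $N_\lambda\cong T_{\bar\lambda}^\kappa$, which is $C_1$-cofinite.

\medskip\noindent\emph{Step 4: a reduction to finitely many vectors.}
Let $\mathcal N=\bigoplus_\lambda N_\lambda$. This is the common kernel of the derivations $\F_i$, so it is a vertex subalgebra. Let $\mathcal C\subset\mathcal N$ be the span of the vectors $b_{(-1)}a$, with $a\in\mathcal N$ and $b\in\W^\kappa$ of positive weight.

Choose a finite set $\Sigma$ of non-zero generators for the monoid of dominant elements of $L$. By Step 3, each $\lambda\in\Sigma$ admits a finite-dimensional graded subspace $U_\lambda\subset N_\lambda$ with $N_\lambda\subset U_\lambda+\mathcal C$. Let $\mathcal B$ be the vertex subalgebra generated by the $U_\lambda$. We claim that
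\begin{equation}\label{eq:BC}
\mathcal N=\mathcal B+\mathcal C .
\end{equation}
The argument is modelled on Nahm's \cite{Nah}.

By \eqref{eq:dom} and the simplicity of the $N_\lambda$, every $N_\lambda$ with $\lambda\neq0$ is spanned by vectors
\[
a^1_{(k_1)}\cdots a^n_{(k_n)}\ket0,\qquad a^j\in N_{\lambda_j}\text{ homogeneous},\quad\lambda_j\in\Sigma .
\]
We use induction on the sum of the weights of the $a^j$. If every $a^j$ lies in $U_{\lambda_j}$, the vector lies in $\mathcal B$. Otherwise we may assume by linearity that some $a^j$ equals $b_{(-1)}a'$, with $b\in\W^\kappa$ of positive weight and $a'\in N_{\lambda_j}$.

Expand the mode of this normally ordered product. Move the negative modes of $b$ to the far left, where they produce elements of $\mathcal C$. Move the non-negative modes to the far right, where they kill $\ket0$. Each commutator replaces $a^j$ by $a'$ and some other $a^l$ by $b_{(k)}a^l$ with $k\geq0$. This lowers the sum of the weights by $k+1$, so the induction applies. Since $N_0\subset\C\ket0+\mathcal C$, this proves \eqref{eq:BC}.

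\medskip\noindent\emph{Step 5: $R(\M)$ is finitely generated.}
The algebra $\mathcal B$ is strongly generated by the iterated non-negative products of vectors from the $U_\lambda$. Indeed, these products and their derivatives span a Lie conformal algebra that generates $\mathcal B$. The weight of an $n$-fold product of this kind is $O(n)$. Its charge is minus a sum of $n$ elements of $\Sigma$, so its length is at least a fixed positive multiple of $n$. Since $h_\mu$ grows quadratically, the product vanishes for large $n$. Thus $\mathcal B$ is strongly finitely generated.

By \eqref{eq:BC}, (W1) and induction on the weight, the image of $\mathcal N$ in $R(\M)$ is generated by a finite set. The $G$-translates of $\mathcal N$ span $\M$. So the $G$-translates of this finite set, which span a finite-dimensional space, generate $R(\M)$.

Thus $R(\M)$ is a finitely generated commutative algebra, and by Step 1 it has only one character. It is therefore finite-dimensional.
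\end{proof}

\section{Application to $\SW_{p,q}$}\label{sec:SW}

Let $q>p\geq1$, with $q-p$ even and $\gcd(p,\frac{q-p}2)=1$. Both parities of $p$ are allowed. Automorphisms are required to preserve parity and the conformal vector. By Theorem \ref{thm:rank1}, $G=PSL_2(\C)$ acts on $\SW_{p,q}$, and
\[
\SW_{p,q}=\V\oplus\bigoplus_{k\geq1}U_{2k}\otimes X_{2k},\qquad\Delta_{2k}=\tfrac12\bigl((k+1)p-1\bigr)\bigl((k+1)q-1\bigr).
\]
Here $U_{2k}$ is the irreducible $G$-module of dimension $2k+1$.

\begin{thm}\label{thm:SW}
\begin{enumerate}
\item $\SW_{p,q}$ is strongly generated by $\tau$, $\omega$, the three top vectors of $U_2\otimes X_2$, and their images under $G_{-1/2}$.
\item $\SW_{p,q}$ is $C_2$-cofinite.
\item The full automorphism group of $\SW_{p,q}$ is $PSL_2(\C)\times\Z_2$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) For even $m\geq2$, let $w_m$ be the top vector of $X_m\subset K[m]$. The products of $X_2\subset K[2]$ with $X_m\subset K[m]$ span a non-zero submodule of $\ker\E\cap K[m+2]=X_{m+2}$. So they span all of it.

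The Neveu--Schwarz commutator and iterate formulas reduce the $w_{m+2}$-component of any such product to that of $Y(a,z)w_m$, with $a=w_2$ or $a=G_{-1/2}w_2$. Hence, for one of these two vectors $a$, the vector $w_{m+2}$ is a non-zero multiple of $a_{(-j-1)}w_m$. Comparing weights,
\[
j\geq\Delta_{m+2}-\Delta_m-\Delta_2-\tfrac12\geq\Delta_4-2\Delta_2-\tfrac12=\tfrac12(pq+p+q-2)>0 .
\]
So $w_{m+2}\in C_2(\SW_{p,q})$. This subspace is stable under $G$ and under the negative Neveu--Schwarz modes. It therefore contains $U_{2k}\otimes X_{2k}$ for all $k\geq2$. Consequently the eight listed vectors generate $R(\SW_{p,q})$, which proves (1).

(2) Every $x\neq0$ is regular, so the associated variety is a point by Proposition \ref{prop:reg}. Together with (1), this shows that $R(\SW_{p,q})$ is finite-dimensional.

(3) The parity automorphism commutes with $G$. It is not in $G$, since it sends $\tau$ to $-\tau$.

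Let $\varphi$ be any automorphism. Since $\Delta_2\geq\frac52$, the space of weight $\frac32$ is $\C\tau$. As $\tau_{(0)}\tau=2\omega$, we have $\varphi\tau=\pm\tau$. After composing with the parity automorphism, we may assume that $\varphi$ fixes $\V$ pointwise. Then $\varphi$ preserves each summand $U_{2k}\otimes X_{2k}$, and acts on $U_2\otimes X_2$ as $\bar\varphi\otimes1$. By (1), $\bar\varphi$ determines $\varphi$.

Identify $U_2$ with $\mathfrak{sl}_2$, with root vectors $e$ and $f$. Since $\bigwedge^2U_2\cong U_2$, equivariance under $G$ gives
\[
Y(u\otimes a,z)(v\otimes a')-Y(v\otimes a,z)(u\otimes a')=[u,v]\otimes\Y_1(a,z)a'
\]
for a bilinear map $\Y_1:X_2\times X_2\to X_2((z))$.

Take $u=e$, $v=f$ and $x\neq0$. By \eqref{eq:exp}, the value of $\chi_x$ on the left side is
\[
e^{\gamma xz}\phi_+(z)-e^{-\gamma xz}\phi_-(z)
\]
with Laurent polynomials $\phi_\pm$. By \eqref{eq:dom} and Lemma \ref{lem:nonzero}, $\phi_+\neq0$ for some $a,a'$. Hence $\Y_1\neq0$.

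It follows that $\bar\varphi$ preserves the Lie bracket. So $\bar\varphi\in\operatorname{Aut}(\mathfrak{sl}_2)=PSL_2(\C)$, and $\varphi\in G$.
\end{proof}

\section*{Concluding remarks and further problems}

Theorems \ref{thm:disc} and \ref{thm:FT}, together with the known rank one case, decide the $C_2$-cofiniteness of $\M_\kappa(\g)$ whenever \eqref{eq:L} holds. We have not treated the non-simply laced cases in which \eqref{eq:L} fails. We have not determined the full automorphism group of $\M_\kappa(\g)$ in higher rank.

By Theorems \ref{thm:FT} and \ref{thm:SW}, the Feigin--Tipunin algebras and the superalgebras $\SW_{p,q}$ have finitely many simple modules. We have not classified these modules. For the Feigin--Tipunin algebras, the natural next step is to compare their module categories with those of small quantum groups, as proposed in \cite{FT}.

\end{document}
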